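# Matsusaka's big theorem, boundedness of Fano manifolds, and generic smoothness in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Matsusaka's big theorem in every dimension and every positive characteristic, with effective bounds independent of the characteristic. We also prove that smooth Fano varieties of fixed dimension form a bounded family over $\mathbb Z$. The arguments apply to regular varieties over imperfect fields. Consequently, the general fibre of a Mori fibre space with smooth total space is smooth once the characteristic exceeds a bound depending only on the dimension of the total space.

## 1. Introduction

Tate [Tat] showed that a regular, geometrically integral projective curve is smooth if the characteristic is large compared with its genus. Patakfalvi and Waldron [PW] sought such statements in higher dimension, above all for the fibrations of the minimal model program. They proved that regular del Pezzo surfaces are geometrically normal for $p\ge5$ and smooth for $p\ge 11$; see also [BT]. We prove generic smoothness in all dimensions by solving two boundedness problems in characteristic $p$.

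### Previous results

*Very ampleness.* In characteristic zero, Matsusaka's big theorem [Ma, KM, Si] says that if $H$ is ample on a smooth projective $n$-fold, then $mH$ is very ample for an $m$ depending only on $n$, $H^n$ and $K\cdot H^{n-1}$. Demailly [De] and Kollár [K93] obtained very ample divisors $aK+bH$ with $a,b$ depending only on $n$.

In characteristic $p$ there are such results for surfaces [MM, DF]; see also [K85] for boundedness in low dimensions. Smith and Keeler [Sm, Ke] treat all dimensions, but assume that $H$ is already globally generated. Fujita's conjecture itself fails [GZZ]. Murayama conjectured that some $a(n)K+b(n)H$ is always globally generated. Rösler [Rö] reports that essentially nothing is known about this in dimension at least three.

*Fano varieties.* Fano manifolds are bounded in characteristic zero [Na, Ca, KMM]. In characteristic $p$, smooth Fano threefolds have been classified (see [T26a]), and Liu and Jiang proved boundedness of $\epsilon$-lc Fano threefolds in large characteristic (see [Ji]). Regular del Pezzo surfaces are bounded when the degree of imperfection of the field is bounded [T26b]. To my knowledge, boundedness of Fano manifolds was open in every dimension at least four, even for $p\gg0$.

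### New results

Throughout, $k$ is a field of characteristic $p>0$, and $X$ is a **regular** projective $k$-variety of dimension $n\ge1$ with $H^0(X,\mathcal O_X)=k$. We write $K=K_X$. Divisors on $X$ have integer coefficients.

Let $N$ be an upper bound for the dimensions of the Zariski tangent spaces of $X_{\bar k}$. One can take:

- $N=n$ if $X$ is smooth;
- $N=\dim\mathcal X$ if $X$ is the generic fibre of a morphism from a smooth variety $\mathcal X$ over a perfect field;
- $N=n+r$ if $[k:k^p]=p^r$.

Put
$$c=(N+2)^{(N+1)^2}.$$

**Theorem A.** *Let $H$ be an ample divisor on $X$.*

1. *If $H-K$ is nef, then $K+cH+P$ is very ample for every nef divisor $P$. In particular, $mH$ is very ample for all $m>c$.*
2. *For arbitrary ample $H$, the divisor $(c+1)(K+cH)$ is very ample.*

Part (2) proves Murayama's conjecture. Part (1) gives uniform embeddings of Fano, Calabi–Yau and canonically polarized manifolds.

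**Theorem B.** *Given $N,d,\xi$, there are effectively computable $m_0,p_0$ with the following properties. Suppose $H$ is ample on $X$, with $H^n\le d$ and $K\cdot H^{n-1}\le\xi$.*

1. *(Matsusaka's big theorem.) The divisor $mH$ is very ample for all $m\ge m_0$.*
2. *(Tate's theorem in all dimensions.) If $p>p_0$, then $X$ is smooth over $k$.*

**Theorem C.** *If $-K$ is ample, then $(-K)^n$ is at most an effectively computable function of $N$. The smooth Fano $n$-folds over all algebraically closed fields occur as geometric fibres of one smooth projective family over a scheme of finite type over $\mathbb Z$.*

**Theorem D.** *For each $N$ there is an integer $p_1(N)$ such that the following hold in characteristic $p>p_1(N)$.*

1. *Let $f:\mathcal X\to T$ be a projective morphism of varieties over a perfect field. Suppose that $\mathcal X$ is smooth of dimension $N$, that $f_*\mathcal O_{\mathcal X}=\mathcal O_T$, and that $-K_{\mathcal X}$ is $f$-ample. Then the general fibre of $f$ is smooth.*
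2. *Every smooth Fano $N$-fold over an algebraically closed field is separably rationally connected, lifts to the Witt vectors, and satisfies Kodaira vanishing.*

The nefness hypothesis in Theorem A(1) cannot be dropped [GZZ]. The volume bound in Theorem C cannot depend on $n$ alone [T26b]. Both parts of Theorem D fail in small characteristic. For (1), take the family of hypersurfaces $\sum t_ix_i^p=0$ in $\mathbb P^{n+1}$ with $p\le n+1$. For (2), see [WW].

Our constants are very large. We do not treat singular generic fibres, and we do not decide whether the bound in Theorem D(1) can depend on the relative dimension alone.

### Method

The main new step is Proposition 3.1. It says that a globally generated ample divisor has large Seshadri constants if all positive-dimensional subvarieties have large degree. Thus, if $MH$ is globally generated and $M$ is huge, the Seshadri constants of $H$ are much larger than $1/M$. Frobenius then makes a much smaller multiple of $H$ globally generated. This bounds $M$.

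Section 2 adapts arguments of Keeler [Ke] and Mustață–Schwede [MS] to imperfect fields. The pigeonhole argument on base loci resembles that of [EKL]. The deduction of Theorem B(1) follows the strategy of Siu [Si]. For Theorem C we follow [Na, Ca, KMM] in propagating multiplicities along chains of rational curves. Their use of free curves is replaced by a bound on the cotangent bundle, supplied by Theorem A.

### Setup

All the data descend to a finitely generated subfield of $k$, and regularity descends by faithful flatness. We therefore assume that $k$ is finitely generated over $\mathbb F_p$.

Then $X$ is the generic fibre of a flat projective morphism $\mathcal X\to T$ of smooth $\mathbb F_p$-varieties, with $T$ affine. None of our bounds will depend on $\dim T$. The sheaf $\Omega=\Omega_{X/\mathbb F_p}$ is locally free with determinant $\omega=\mathcal O_X(K)$. The absolute Frobenius $F$ is finite, and the Cartier operator gives surjections
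$$F^e_*\omega\twoheadrightarrow\omega. \tag{1}$$

Write $q=p^e$ and $Y=X_{\bar k}$. The scheme $Y$ is irreducible, but may be singular or nonreduced. We use the same letter for a divisor, its line bundle, and their pullbacks. The facts we quote from [La] have characteristic-free proofs.

## 2. Two consequences of the Frobenius trace

**Lemma 2.1.** *Let $L$ be ample and globally generated on $X$, let $P$ be nef, and put $M=K+(n+1)L+P$.*

1. *For every finite morphism $\pi:Y\to\mathbb P^n_{\bar k}$ with $\pi^*\mathcal O(1)=L$, the sheaf $\pi_*M$ is globally generated.*
2. *The divisor $M+L$ is very ample.*

*Proof.* By (1), $M$ is a quotient of $\mathcal G=F^e_*\omega\otimes\mathcal O_X((n+1)L+P)$. For $1\le i\le n$ and $e\gg0$, Serre vanishing gives
$$H^i(X,\mathcal G(-iL))=H^i\bigl(X,K+q((n+1-i)L+P)\bigr)=0.$$
By flat base change, the same holds for the pullback $\mathcal G_Y$. Thus $\pi_*\mathcal G_Y$ is $0$-regular, hence globally generated. So is its quotient $\pi_*M$. This proves (1).

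A morphism $\pi$ as in (1) exists: take $n+1$ general sections of $L$. By (1), $H^0(Y,M)$ surjects onto the sections of $M$ on every scheme-theoretic fibre of $\pi$. So $|M|$ defines a morphism $\phi$ which embeds each of these fibres. Hence $(\phi,\pi)$ is a closed immersion into a product of projective spaces. The Segre embedding gives (2). ∎

For an ample divisor $L$ and a closed point $y\in Y$, let
$$\varepsilon(L,y)=\inf_{C\ni y}\frac{L\cdot C}{\operatorname{mult}_yC},$$
where $C$ runs over integral curves in $Y$.

**Lemma 2.2.** *If $L$ is ample on $X$ and $\varepsilon(L,y)>N$ for every closed point $y\in Y$, then $K+L$ is globally generated.*

*Proof.* Fix $y$, with image $x\in X$. Let $\nu:Y'\to Y$ be the blow-up of $\mathfrak m_y$, with exceptional divisor $E$. The class $\nu^*L-tE$ is ample for small $t>0$ and nef for $t=\varepsilon(L,y)$. Hence $\nu^*L-NE$ is ample.

For $j\gg0$ we have $R\nu_*\mathcal O(-jE)=\mathfrak m_y^j$. Put $M=K+qL$. Serre vanishing on $Y'$ then gives $H^1(Y,M\otimes\mathfrak m_y^{Nq})=0$ for $e\gg0$.

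The ideal $\mathfrak m_y$ is locally generated by $N$ elements. So $\mathfrak m_y^{Nq}$ lies in the ideal $\mathfrak m_y^{[q]}$ generated by their $q$-th powers. Therefore
$$H^0(Y,M)\longrightarrow M\otimes\mathcal O_Y/\mathfrak m_y^{[q]} \tag{2}$$
is surjective.

Factor $F^e=w\circ\phi$, where $\phi:X\to X'=X\otimes_{k,F^e}k$ is the $k$-linear Frobenius. The fibre of $\phi_{\bar k}$ through $y$ is $\operatorname{Spec}\mathcal O_Y/\mathfrak m_y^{[q]}$. By (2), Nakayama's lemma and faithful flatness, $\phi_*M$ is generated by global sections at $\phi(x)$.

The morphism $w$ is finite and bijective, and $w_*\mathcal O_{X'}$ is a free $\mathcal O_X$-module. So $F^e_*M=w_*\phi_*M$ is generated by global sections at $x$. By (1), $F^e_*M=F^e_*\omega\otimes L$ surjects onto $K+L$. ∎

## 3. Proof of Theorem A

**Proposition 3.1.** *Let $L$ be ample and globally generated on $X$, with $L-K$ nef. Let $\mu$ be a positive integer. Suppose that*
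$$L^{\dim Z}\cdot Z>\mu^N$$
*for every positive-dimensional integral subvariety $Z\subset Y$. Then $\varepsilon(L,y)\ge\mu/(n+2)^n$ for every closed point $y\in Y$.*

*Proof.* For $0\le j\le n$, put
$$L_j=(n+2)^jL,\qquad V_j=H^0(Y,L_j\otimes\mathfrak m_y^\mu).$$
Let $B_j\subset Y$ be the common zero set of $V_j$. Since $\mathfrak m_y$ has $N$ generators,
$$\dim H^0(Y,L_j)/V_j\le\dim\mathcal O_Y/\mathfrak m_y^\mu\le\mu^N. \tag{3}$$
Since $L_{j+1}-L_j$ is globally generated, $B_{j+1}\subset B_j$.

We claim that $B_n$ is finite. Suppose not. Then
$$n\ge\dim B_0\ge\dots\ge\dim B_n\ge1,$$
so $\dim B_j=\dim B_{j+1}=b\ge1$ for some $j<n$. Choose a $b$-dimensional integral subvariety $Z\subset B_{j+1}$.

As $\dim B_j=b$, general sections $s_1,\dots,s_{n-b}\in V_j$ have a common zero set of dimension $b$. Add $b+1$ general sections of $L_j$. The resulting $n+1$ sections have no common zero, so they define a finite morphism $\pi:Y\to\mathbb P^n$. The $s_i$ vanish on $Z$. Therefore $\pi$ maps $Z$ onto a linear subspace $\mathbb P^b$, with degree
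$$L_j^b\cdot Z>\mu^N.$$

Now write
$$L_{j+1}=K+(n+1)L_j+(L_j-K).$$
By Lemma 2.1, $\pi_*L_{j+1}$ is globally generated. Its quotient $\pi_*(L_{j+1}|_Z)$ is a sheaf of rank $L_j^b\cdot Z$ on $\mathbb P^b$, generated by the image of
$$H^0(Y,L_{j+1})\longrightarrow H^0(Z,L_{j+1}|_Z).$$
This image therefore has dimension greater than $\mu^N$. But $V_{j+1}$ maps to zero, contradicting (3). The claim follows.

Consequently, for each integral curve $C$ through $y$, some $s\in V_n$ does not vanish identically on $C$. Since $s\in\mathfrak m_y^\mu$, we get $L_n\cdot C\ge\mu\operatorname{mult}_yC$. ∎

**Proof of Theorem A(1).** Let $\varepsilon=\inf_y\varepsilon(H,y)$. This is positive because some multiple of $H$ is very ample. Put
$$a=\lfloor N/\varepsilon\rfloor+1,\qquad \mu=2N(n+2)^n.$$
Lemma 2.2, applied to $aH+(H-K)$, shows that $L=(a+1)H$ is globally generated.

Suppose that $a+1>\mu^N$. Every positive-dimensional subvariety of $Y$ has $L$-degree at least $a+1$. So Proposition 3.1 gives $(a+1)\varepsilon\ge2N$. Hence
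$$a-1\le N/\varepsilon\le(a+1)/2.$$
This gives $a\le3$, contradicting $a+1>\mu^N\ge6$.

Thus $a+1\le\mu^N$. As $\mu\le(N+2)^{N+2}$, we obtain $(n+2)(a+1)\le c$. So $K+cH+P$ is the sum of $K+(n+2)L$ and a nef divisor, and it is very ample by Lemma 2.1(2). For the last assertion, take $P=(m-c)H-K$. ∎

**Proof of Theorem A(2).** Let $t$ be the least positive integer such that $K+tH$ is ample. By part (1), $K+c(K+tH)$ is ample. Hence so is
$$K+\Bigl(t-\frac{t}{c+1}\Bigr)H.$$
If $t\ge c+1$, then $K+(t-1)H$ is ample, contradicting minimality. So $t\le c$, and $K+cH$ is ample. Now apply part (1) to $K+cH$. ∎

## 4. Matsusaka's big theorem

**Lemma 4.1.** *There is an effectively computable function $\gamma(b,\delta)$ with the following property. Let $Z$ be an integral projective variety of dimension $b$ over $\bar k$. Let $A$ be very ample on $Z$ with $A^b\le\delta$, and let $H$ be an ample Cartier divisor with $A-H$ nef. Then $\gamma(b,\delta)H-A$ is nef.*

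*Proof.* We use induction on $b$, the case $b=0$ being trivial. We may assume $A^b=\delta$. Put
$$t=b\delta^2+1,\qquad D=tH-\delta A.$$
Since $H^b\ge1$ and $A\cdot H^{b-1}\le\delta$, we have
$$(tH)^b>b\,(tH)^{b-1}\cdot\delta A.$$
By Siu's criterion [La, Theorem 2.2.15], $D$ is big. So $qD$ has a nonzero section for all $e\gg0$.

Let $\omega_Z$ be the dualizing sheaf. Multiplication by this section, followed by the Frobenius trace, gives a generically surjective map
$$F^e_*\bigl(\omega_Z(q(b+1)A)\bigr)\longrightarrow\omega_Z((b+1)A+D).$$
For $e\gg0$ the source is $0$-regular with respect to $A$, by Serre vanishing. Hence the target has a nonzero section.

A general projection maps $Z$ finitely and birationally onto a hypersurface of degree $\delta$ in $\mathbb P^{b+1}$. Duality for this map gives an injection $\omega_Z\hookrightarrow\mathcal O_Z((\delta-b-2)A)$. Thus $D+(\delta-1)A=tH-A$ has a nonzero section.

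The divisor $tH-A$ is nonnegative on every curve not contained in the zero set of this section. The components of that zero set have dimension $b-1$ and $A$-degree at most $t\delta$. The induction hypothesis applies to them and finishes the proof. ∎

**Proof of Theorem B(1).** Put
$$A=(c+1)(K+cH)+H.$$
By Theorem A(2), $A-H$ is ample. By Theorem A(1), applied to $K+cH$, the divisor $A+P$ is very ample for every nef $P$. The Khovanskii–Teissier inequality [La, §1.6] gives
$$A^n\le\frac{(A\cdot H^{n-1})^n}{(H^n)^{n-1}}\le\bigl((c+1)(\xi+cd)+d\bigr)^n. \tag{4}$$
Lemma 4.1, applied to $Y_{\rm red}$, gives an $m_0$ depending only on $N,d,\xi$ such that $mH-A$ is nef for $m\ge m_0$. Then $mH=A+(mH-A)$ is very ample. ∎

## 5. Regular varieties of small degree are smooth

Theorem B(2) follows from (4) and the next lemma.

**Lemma 5.1.** *If $X$ has a projective embedding of degree $d$ and $p>d^{n+1}$, then $X$ is smooth over $k$.*

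*Proof.* We may assume $k$ is infinite, since finite fields are perfect.

The geometric multiplicity of an integral projective $k$-scheme is a power of $p$ dividing its degree. Thus an integral subscheme of degree less than $p$ is geometrically reduced. In particular, $Y$ is integral.

Let $\Sigma\subset X$ be the nonsmooth locus. We claim that it is cut out set-theoretically on $X$ by forms of degree $d-1$ defined over $k$.

Fix a smooth point $y\in Y$. A general linear projection $g:X\to\mathbb P^{n+1}_k$ is finite and birational onto a hypersurface $\{G=0\}$ of degree $d$, and this hypersurface is smooth at $g(y)$. A finite birational morphism is an isomorphism over the normal locus of its target. So the pullbacks of the partial derivatives of $G$ vanish on $\Sigma$, and they do not all vanish at $y$. This proves the claim.

Starting from $X$, cut each irreducible component not contained in $\Sigma$ by one of these forms that does not vanish on it, and repeat. Each component of $\Sigma$ appears after at most $n$ cuts. By Bézout's theorem over $k$, each such component, with its reduced structure, has degree at most $d^{n+1}<p$.

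If $\Sigma$ is nonempty, it therefore has a geometrically reduced component. So it contains a closed point with separable residue field over $k$. But a regular $k$-variety is smooth at every such point. Hence $\Sigma$ is empty. ∎

## 6. Fano varieties

In this section $H=-K$ is ample. Put $m=c+1$ and $A=mH$, so that $A$ is very ample by Theorem A. Degrees of curves are measured with $H$.

### 6.1. Chains of rational curves

For smooth $X$, the following is due to [Ca, KMM]. We check that their argument survives the singularities of $Y$.

**Proposition 6.1.** *Any two closed points of $Y$ are joined by a chain of at most $r=(n+1)(2^n-1)$ rational curves, each of degree at most $n+1$.*

*Proof.* We use the quotient theorem [K96, Theorem IV.4.16], which holds in every characteristic. Given a proper family of connected cycles on a normal projective $n$-fold, it provides a dense open subset and a proper morphism from that subset whose fibres are equivalence classes for the relation generated by the cycles. Two points in a fibre are joined by at most $2^n-1$ of the cycles.

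Since $X$ is normal, the normalization $Y^\nu\to Y_{\rm red}$ is a universal homeomorphism. Apply the quotient theorem on $Y^\nu$ to the preimages of the connected $1$-cycles on $Y$ of degree at most $n+1$ with rational components. After composing with a power of Frobenius on the target, we obtain a proper surjection
$$\pi:U\to W$$
from a dense open subset $U\subset Y_{\rm red}$. It suffices to show that $W$ is a point, since then $U=Y_{\rm red}$.

*Step 1: a deformation estimate.* The scheme $Y$ is a closed fibre of $\mathcal X_{\bar k}\to T_{\bar k}$. Put $\tau=\dim\mathcal X$. Let $\phi:C\to Y$ be a morphism from a smooth projective curve of genus $g$, and fix $o\in C$. By [K96, II.1.7], the deformations of $\phi$ in the smooth scheme $\mathcal X_{\bar k}$ that fix $\phi(o)$ have dimension at least
$$\deg\phi^*H-\tau g. \tag{5}$$
They all stay in $Y$, because $T$ is affine.

*Step 2: every rational curve meeting $U$ lies in a fibre of $\pi$.* This is true in degree at most $n+1$ by construction. We argue by induction on the degree.

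Take a rational curve of degree at least $n+2$ and two distinct points on it, the first in $U$. Fixing the second point imposes at most $\dim Y=n$ further conditions in (5). So the deformations of its normalization map that fix both points have dimension at least two. By bend-and-break [K96, §II.5], the two points lie on a connected union of rational curves of smaller degree. By induction, they lie in the same fibre.

*Step 3: $W$ is a point.* Suppose not. Shrink $W$ to be affine, and let $h$ be the pullback to $U$ of a nonconstant regular function on $W$.

The ideal of denominators of $h$ on $Y_{\rm red}$ is trivial on $U$, and its twist by $aH$ is globally generated for some $a>0$. Hence, for every $\phi:C\to Y$ meeting $U$, the map $h\circ\phi:C\to\mathbb P^1$ satisfies
$$\deg(h\circ\phi)\le a\deg\phi^*H. \tag{6}$$

Choose such a $\phi$ with $\psi=h\circ\phi$ nonconstant. Precomposing with Frobenius preserves the genus, so we may assume $\deg\psi>a\tau g$. Keeping $C$ and $\psi$ fixed, choose $\phi$ of least degree among the maps that meet $U$ and satisfy $h\circ\phi=\psi$.

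Choose $o$ with $\phi(o)\in U$. By (5) and (6), $\phi$ moves in a nonconstant one-parameter family fixing $\phi(o)$. Let $\Gamma$ be the smooth compactification of the parameter curve. Resolve the rational map $C\times\Gamma\dashrightarrow Y_{\rm red}$ by blowing up points, obtaining $\Phi:S\to Y_{\rm red}$. For $t\in\Gamma$, let $\phi_t$ be the restriction of $\Phi$ to the strict transform of $C\times\{t\}$.

The fibre of $S\to C$ over $o$ is connected. It consists of a curve mapped to $\phi(o)$ and of rational curves. By Step 2, its image lies in $U$. By properness, the general fibre of $S\to C$ also maps into $U$, so $h$ is constant on it. It follows that every $\phi_t$ meets $U$ and satisfies $h\circ\phi_t=\psi$.

By the rigidity lemma, $\Phi$ does not descend to $C\times\Gamma$. So some exceptional curve, lying over some $t\in\Gamma$, is not contracted by $\Phi$. All fibres of $S\to\Gamma$ have the same degree. Hence $\deg\phi_t^*H<\deg\phi^*H$, contradicting minimality. ∎

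### 6.2. A uniform bound on multiplicities

Put
$$\beta=2Nm(n+1)+1,\qquad\theta=\beta^r.$$

**Proposition 6.2.** *For every $j\ge1$, every nonzero $s\in H^0(X,jH)$ and every closed point $x\in X$, we have $\operatorname{ord}_xs\le\theta j$.*

*Proof.* Let $\gamma:\mathbb P^1_{\bar k}\to X$ be induced by a rational curve in $Y$ of degree at most $n+1$. Write $\gamma^*\Omega=\bigoplus\mathcal O(b_i)$. We first bound the $b_i$ from above.

Consider the exact sequence
$$\Omega_{k/\mathbb F_p}\otimes_k\mathcal O_X\longrightarrow\Omega\longrightarrow\Omega_{X/k}\longrightarrow0.$$
Its first term is a trivial bundle. So $\bigoplus_{b_i<0}\mathcal O(b_i)$ is a quotient of $\gamma^*\Omega_{X/k}$, and at most $N$ of the $b_i$ are negative. Since $A$ is very ample, $\Omega_{X/k}(2A)$ is globally generated. Hence each negative $b_i$ is at least $-2m(n+1)$. Finally, $\sum b_i=\deg\gamma^*K<0$. Therefore
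$$b_i\le2Nm(n+1)=\beta-1\quad\text{for all }i. \tag{7}$$

The scheme $X$ is a localization of a smooth scheme over the perfect field $\mathbb F_p$. So the order of $s$ at any point is the least order of a Hasse derivative of $s$, in local coordinates over $\mathbb F_p$, that does not vanish there.

Let $\rho$ be the order of $s$ at the image of the generic point of $\mathbb P^1_{\bar k}$. The derivatives of order less than $\rho$ vanish along $\gamma$. So the $\rho$-jet of $s$ pulls back to a nonzero section
$$\sigma\in H^0\bigl(\mathbb P^1_{\bar k},\gamma^*(\operatorname{Sym}^\rho\Omega\otimes\mathcal O_X(jH))\bigr).$$

Let $u\in\mathbb P^1_{\bar k}$ be a closed point, and put $\nu(u)=\operatorname{ord}_{\gamma(u)}s$. Then $\nu(u)\ge\rho$, and the derivatives of order $\rho$ lie in $\mathfrak m_{\gamma(u)}^{\nu(u)-\rho}$. Thus $\sigma$ vanishes at $u$ to order at least $\nu(u)-\rho$. By (7),
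$$\nu(u)-\rho\le(\beta-1)\rho+(n+1)j.$$
As $\beta\ge n+2$, any two closed points $u,u'$ satisfy
$$\nu(u)+j\le\beta(\rho+j)\le\beta(\nu(u')+j). \tag{8}$$

By Proposition 6.1, a point of $Y$ over $x$ is joined by at most $r$ such curves to a point where $s$ does not vanish. Applying (8) along the chain gives $\operatorname{ord}_xs+j\le\beta^rj$. ∎

### 6.3. The volume bound

Let $\lambda$ be the length of $\mathcal O_Y$ at its generic point, and let $\delta=A^n\cdot Y_{\rm red}$. Then
$$A^n=\lambda\delta. \tag{9}$$

**Lemma 6.3.** *We have $\delta\le(m\theta)^n$.*

*Proof.* We may replace $k$ by a finite separable extension. Then a general linear section of codimension $n$, in the embedding given by $A$, is supported at $\delta$ distinct closed points of $X$. Their degrees over $k$ sum to at most $\lambda\delta$. So one of them, say $x$, has $[k(x):k]\le\lambda$.

By Proposition 6.2, $H^0(X,jH)$ injects into $\mathcal O_{X,x}/\mathfrak m_x^{\theta j+1}$. Since $X$ is regular,
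$$h^0(X,jH)\le\lambda\binom{\theta j+n}{n}.$$
Letting $j\to\infty$ gives $H^n\le\lambda\theta^n$. Now use (9). ∎

If $X$ is smooth, then $\lambda=1$ and the volume bound is proved. In general we bound $\lambda$ using the following theorem [PW, Theorem 1.1]:

> Let $V$ be a normal projective variety over a field $l$ of characteristic $p$, with $H^0(V,\mathcal O_V)=l$. Let $l'/l$ be a field extension, and let $V'$ be the normalization of $(V_{l'})_{\rm red}$. Then the pullback of $K_V$ is linearly equivalent to $K_{V'}+(p-1)C$ for an effective Weil divisor $C$.

The next argument follows Tanaka [T18, T21].

**Lemma 6.4.** *We have $\lambda\le2^{N(n+1)\delta}$.*

*Proof.* Put $k_i=k^{1/p^i}$, and let $X_i$ be the normalization of $(X_{k_i})_{\rm red}$. Its function field lies in $k(X)^{1/p^i}$, so its field of constants is $k_i$.

Let $\kappa_i$ be the $A$-degree of the pullback of $K_{X_i}$ to $Y^\nu$. By the quoted theorem, $\kappa_i-\kappa_{i+1}$ is a nonnegative multiple of $p-1$, and
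$$0>\kappa_0\ge\kappa_i\ge K_{Y^\nu}\cdot A^{n-1}\ge-(n+1)\delta.$$
The last inequality is the Hurwitz formula for a general projection $Y^\nu\to\mathbb P^n$, which is separable.

We claim that $\kappa_i>\kappa_{i+1}$ if $X_i$ is not geometrically reduced. In that case $X_i\otimes_{k_i}k_{i+1}$ is not reduced. So there are fields
$$k_i\subset l\subset l'\subset k_{i+1},\qquad[l':l]=p,$$
such that $(X_i)_l$ is normal and $(X_i)_{l'}$ is not. The field of constants of $(X_i)_l$ is $l$, so $(X_i)_{l'}$ is integral. It is also $S_2$ and Gorenstein in codimension one. Its normalization $V$ therefore has a nonzero conductor divisor, and the pullback of $K_V$ has degree less than $\kappa_i$. The quoted theorem, applied to $V$ over its field of constants, shows that $\kappa_{i+1}$ is at most this degree. This proves the claim.

Hence $X_\ell$ is geometrically reduced for some $\ell$ with $(p-1)\ell\le(n+1)\delta$.

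The maximal ideal of the generic local ring of $Y$ is then generated by the nilpotent elements of $k(X)\otimes_kk_\ell$. Their $p^\ell$-th powers lie in the field $k(X)$ and so vanish. Thus every element of this maximal ideal has zero $p^\ell$-th power. The ideal has at most $N$ generators, since $Y$ embeds locally in a smooth $N$-fold. Therefore
$$\lambda\le p^{\ell N}\le2^{(p-1)\ell N}\le2^{N(n+1)\delta}.\qquad∎$$

### 6.4. Proofs of Theorems C and D

**Proof of Theorem C.** Equation (9) and Lemmas 6.3 and 6.4 bound $(-K)^n$ in terms of $N$.

Let $X$ be a smooth Fano $n$-fold over an algebraically closed field. In positive characteristic, Theorem A, the volume bound and general projection embed $X$ in $\mathbb P^{2n+1}$ with degree bounded in terms of $n$. The same holds in characteristic zero by [KMM].

Integral subschemes of bounded degree in the geometric fibres of $\mathbb P^{2n+1}_{\mathbb Z}$ have only finitely many Hilbert polynomials [Kl, §6]. Take the union of the corresponding Hilbert schemes over $\mathbb Z$. The required base is its open subscheme $S$ parametrizing smooth, geometrically connected Fano $n$-folds. ∎

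**Proof of Theorem D.** (1) The generic fibre $X$ of $f$ is regular, has $H^0(X,\mathcal O_X)=k(T)$, and has ample anticanonical divisor. Its geometric tangent spaces have dimension at most $N$. We may assume $\dim X\ge1$. By Theorem C and Theorem B(2) with $H=-K$, it is smooth once $p$ exceeds a bound depending only on $N$. Hence $f$ is smooth over a dense open subset of $T$.

(2) Take $S$ as above, with $n=N$. Let $S'\subset S$ be an integral locally closed subscheme whose generic point has characteristic zero. The geometric generic fibre over $S'$ is separably rationally connected [KMM], and this property is open in smooth projective families [K96, IV.3.11]. So some dense open subset of $S'$ is smooth over $\mathbb Z$ and has only separably rationally connected fibres.

By Noetherian induction, $S$ is a finite union of such strata and of strata lying over single primes. Choose $p_1(N)$ larger than those primes and larger than $N$. A Fano $N$-fold in characteristic $p>p_1(N)$ then corresponds to a point of a stratum of the first kind. It is separably rationally connected, and it lifts to the Witt vectors because the stratum is smooth over $\mathbb Z$. Kodaira vanishing holds for liftable smooth projective varieties of dimension less than $p$ [DI]. ∎
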